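\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newcommand{\pr}{\par\vspace{3mm}\noindent[{\bf Proof}]\quad}
\newcommand{\prof}[1]{\par\vspace{3mm}\noindent[{\bf Proof of Theorem \ref{#1}}]\quad}
\newcommand{\prend}{\hfill\rule[-2pt]{3pt}{6pt}\par\vspace{3mm}}
\newcommand{\1}{{\bf 1}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\CG}{{\cal G}}
\newcommand{\wt}{{\rm wt}}
\newcommand{\Tr}{{\rm Tr}}
\newcommand{\ceff}{c_{\rm eff}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}
\newtheorem{prn}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{cry}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}

\begin{document}
\title{Twist accumulation and a spectral criterion for the regularity of unitary vertex operator algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

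\begin{abstract}
We prove that a compact unitary conformal field theory is rational if and only if its set of left conformal weights is discrete. In the irrational case the weights accumulate at $(c-\ceff)/24$, where $\ceff$ measures the growth of the chiral algebra. The same dichotomy holds for every commutant pair defined by a real conformal vector of a regular unitary VOA. No assumption is made on generators of the algebras. The main step compares the character of an irrational unitary VOA with that of a free boson.
\end{abstract}

\section{Introduction}

Zhu \cite{Z} proved that the trace functions of a regular vertex operator algebra (VOA) are modular. Krauel and Miyamoto \cite{KM} extended this to a splitting $\omega=e+f$ of the Virasoro element, with one variable for each summand, and applied it to pairs of regular commutants. For such a pair the two-variable trace is a finite sum of products of characters. However, their transformation law holds for many other splittings, including those with irrational central charges \cite{HKOC}. It is natural to ask what it implies in that case, and whether the trace function detects regularity.

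The partition function of a two-dimensional conformal field theory (CFT) obeys a law of the same form, and there the question is known as twist accumulation. In an irrational theory, the left conformal weights are expected to accumulate at $(c-\ceff)/24$, where $\ceff$ (also written $c_{\rm currents}$) is the effective central charge of the chiral algebra. For the Virasoro algebra this was argued in \cite{CLWY,BOSW} and proved, assuming a twist gap, in \cite{PQR}. For $W_N$-algebras see \cite{ACHMP}. These arguments use an explicit formula for the vacuum character. The purpose of this paper is to prove accumulation for an arbitrary chiral algebra. We first fix notation.

We write $Y(a,z)=\sum a_nz^{-n-1}$. For homogeneous $a$ we put $a(k)=a_{\wt(a)-1+k}$, so that $a(k)$ lowers weights by $k$ and $\omega(k)=L(k)$. A unitary VOA \cite{DL} has a positive definite Hermitian form $(\cdot,\cdot)$ and an antilinear involution $\theta$ with
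\begin{equation}\label{adj}
a(k)^*=(-1)^{\wt(a)}\sum_{j\ge0}\frac1{j!}\,(L(1)^j\theta a)(-k).
\end{equation}
All unitary VOAs below are simple, hence self-dual and of CFT-type. By Dong, Ren, Xu and Zhu \cite[Theorem 1]{DRXZ}, rationality, $C_2$-cofiniteness and regularity are equivalent for them. We set
$$H_V(t)=\sum_n(\dim V_n)e^{-nt},\qquad \gamma(V)=\limsup_{t\downarrow0}\,t\log H_V(t),\qquad \ceff(V)=\frac{6\gamma(V)}{\pi^2}.$$
A subset of $[0,\infty)$ is called discrete if each bounded interval contains finitely many of its points.

Let $V$ be a regular unitary VOA with simple modules $V=W^1,\ldots,W^r$. Let $e\in V_2$ be a conformal vector of central charge $c_e$ which is real, meaning that $\theta e=e$ and $L(1)e=0$. Put $f=\omega-e$. The commutants $U={\rm Com}_V(f)$ and $U^c={\rm Com}_V(e)$ are unitary VOAs with Virasoro elements $e$ and $f$ (see \cite{FZ,DL}). Let $\Sigma_e$ be the set of eigenvalues of $e(0)$ on $W^1\oplus\cdots\oplus W^r$. Our first result is proved in Section \ref{S4}.

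\begin{thm}\label{T1}
The following are equivalent: {\rm (i)} $U$ is regular; {\rm (ii)} $U^c$ is regular; {\rm (iii)} $\Sigma_e$ is discrete. If they fail, then $(c_e-\ceff(U))/24$ is the limit of a strictly decreasing sequence in $\Sigma_e$.
\end{thm}

For the second result we need only the following properties of a compact unitary CFT. It is a Hilbert space with commuting self-adjoint operators $L_0,\bar L_0\ge0$ such that:
\begin{itemize}
\item[(C1)] $Z(t,t')=\Tr\, e^{-t(L_0-c/24)-t'(\bar L_0-\bar c/24)}$ is finite for all $t,t'>0$, and $L_0-\bar L_0$ has integral spectrum.
\item[(C2)] $Z(4\pi^2/t,4\pi^2/t')=Z(t,t')$.
\item[(C3)] The finite energy vectors in $\ker\bar L_0$ and in $\ker L_0$ form unitary VOAs $A$ and $\bar A$, graded by $L_0$ and $\bar L_0$, of central charges $c$ and $\bar c$. The space of all finite energy vectors is a weak $A\otimes\bar A$-module whose Virasoro zero modes are $L_0$ and $\bar L_0$.
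\end{itemize}
Here (C2) is the usual invariance under $\tau\mapsto-1/\tau$, continued analytically to independent $\tau$ and $\bar\tau$. The theory is rational if $A$ and $\bar A$ are regular. Its finite energy vectors then form a finite sum of simple $A\otimes\bar A$-modules. We denote the joint eigenvalues of $L_0,\bar L_0$ by $(h,\bar h)$. The next theorem is proved in Section \ref{S5}.

\begin{thm}\label{T2}
A compact unitary CFT is rational if and only if the spectrum of $L_0$ is discrete. Suppose it is irrational, and put $h_*=(c-\ceff(A))/24$. Then the following hold for every $\delta>0$.
\begin{itemize}
\item[{\rm (i)}] Infinitely many distinct weights $h$ lie in $(h_*,h_*+\delta)$.
\item[{\rm (ii)}] The number of states with $h_*<h<h_*+\delta$ and $\bar h\le X$ is $\exp\big((2\pi+o(1))\sqrt{\bar cX/6}\big)$ as $X\to\infty$.
\item[{\rm (iii)}] There are $A\otimes\bar A$-primary states with infinitely many distinct weights $h\in(0,h_*+\delta)$.
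\end{itemize}
\end{thm}

Since the twist of a state is $2\min(h,\bar h)$, the twist gap of an irrational theory is at most $(c-\ceff(A))/12$. In particular it vanishes when $\ceff(A)=c$.

In both settings, modular invariance expresses the vacuum character as the Laplace transform of a positive measure, supported on the closure of the spectrum. The difficulty is to show that this measure has no atom at the bottom of its support. That is the content of the following bound, proved in Section \ref{S3}.

\begin{thm}\label{T3}
Let $V$ be a unitary VOA with $\gamma=\gamma(V)<\infty$. If $V$ is not $C_2$-cofinite, then
\begin{equation}\label{bound}
H_V(t)\le e^{(\gamma-\pi^2/6)/t}\prod_{k\ge1}(1-e^{-kt})^{-1}\qquad(t>0).
\end{equation}
In particular $H_V(t)=O(\sqrt t\,e^{\gamma/t})$ as $t\downarrow0$.
\end{thm}

Equality holds for the free boson $M(1)$. In Theorem \ref{T3}, positivity enters only through the next result, which is proved in Section \ref{S2}.

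\begin{thm}\label{T4}
A unitary VOA $V$ is $C_2$-cofinite if and only if $\omega$ is nilpotent in the commutative algebra $R_V=V/C_2(V)$.
\end{thm}

Two recent papers are close to our proofs. Dong, Gao, Ren and Zhu \cite{DGRZ} attach a graded vertex algebra to each point of ${\rm Specm}\,R_V$ when $V$ is strongly finitely generated. They compare its character with that of $V$, and they use oscillator factors in it to prove Zhu's conjecture for such $V$. Their construction and this strategy are the basis of Section \ref{S3}, and Lemmas \ref{L8} and \ref{L11} are adapted from their Section 3. What is new there is the removal of finite generation, which is not given for a commutant or a chiral algebra. In \cite{DRXZ}, the nonzero components of $R_V$ of large weight are used to show that a unitary VOA is $C_2$-cofinite if $\omega$ is algebraic in Zhu's algebra. Theorem \ref{T4} concerns nilpotence in $R_V$ and is proved by a different estimate. That estimate, Lemma \ref{L5}, is an algebraic relative of the quantum energy inequalities of \cite{FH}.

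\section{Preliminaries and nilpotence of the Virasoro element}\label{S2}

In this section $V$ is unitary and $S$ is the orthogonal complement of $C_2(V)$. The image of $a(-k)$ lies in $C_2(V)$ for $k>\wt(a)$, and so does the image of $L(-1)$. By (\ref{adj}), every $\phi\in S$ therefore satisfies
\begin{equation}\label{soft}
L(1)\phi=0,\qquad a(k)\phi=0\quad\mbox{for }k>\wt(a).
\end{equation}
We use the linear energy bounds $\|L(k)v\|\le C_k\|(L(0)+1)v\|$ of \cite{GW}. As a Virasoro module, $V$ is generated by $\1$ and by primary vectors $x$ of positive weight with $x(k)^*=x(-k)$. We call such $x$ Hermitian.

Let $\phi\in S\cap V_n$, $n\ge1$, be a Virasoro primary unit vector, and put $m(a)=(\phi,a(0)\phi)$. The formulas for $Y(L(-1)a,z)$ and $Y(L(-2)a,z)$ give
\begin{equation}\label{mL}
m(L(-1)a)=-\wt(a)\,m(a),\qquad m(L(-2)a)=(n+\wt(a))\,m(a).
\end{equation}
We write $\lesssim$ for an inequality up to a constant independent of $n$ and $\phi$.

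For a Hermitian primary $x\neq0$ of weight $w$, set $g(k)=\|x(-k)\phi\|^2$. By (\ref{soft}), $g(k)=0$ for $k<-w$, while
\begin{equation}\label{comm}
g(k)=(\phi,[x(k),x(-k)]\phi)=\sum_{i=0}^{2w-1}\binom{k+w-1}{i}m(x_ix)\qquad(k>w).
\end{equation}
This is a nonzero polynomial in $k$, since $x_{2w-1}x$ is a nonzero multiple of $\1$. For $\eps>0$ we may thus define
$$G(\eps)=\sum_kg(k)e^{-2\eps k}>0,\qquad E(\eps)=-\frac{G'(\eps)}{2G(\eps)}.$$

\begin{lmm}\label{L5}
There are constants $w_0,n_0$, depending only on the central charge $c$, such that $2\eps E(\eps)\ge w$ whenever $w\ge w_0$, $n\ge n_0$ and $0<\eps\le n^{-1/2}$.
\end{lmm}

\pr
The vector $\psi=\sum_ke^{-\eps k}x(-k)\phi$ lies in the Hilbert completion of $V$, in the domain of all powers of $L(0)$, and $\|\psi\|^2=G$. From $[L(j),x(k)]=((w-1)j-k)x(j+k)$ we obtain
\begin{equation}\label{Lpsi}
L(j)\psi=e^{-\eps j}(wj+L(0)-n)\psi\qquad(j>0).
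\end{equation}
Consequently, for every $j\in\Z$,
$$(\psi,L(j)\psi)/G=e^{-\eps|j|}(w|j|+E)+n\delta_{j,0}.$$

Let $(a_j)_{j\ge1}$ be a finitely supported real sequence with $\sum a_je^{-\eps j}=0$, and let $L_\pm=\sum a_jL(\pm j)$. By (\ref{Lpsi}), $L_+\psi=\lambda\psi$ for a real number $\lambda$. Then $(\psi,L_-\psi)=\lambda G$, so $\|L_-\psi\|\ge\|L_+\psi\|$. In other words $(\psi,[L_+,L_-]\psi)\ge0$, which reads
\begin{equation}\label{QEI}
\sum_{j,k}a_ja_k(j+k)e^{-\eps|j-k|}\big(E+w|j-k|\big)+\sum_ja_j^2\Big(2nj+\frac c{12}(j^3-j)\Big)\ge0.
\end{equation}

To choose the $a_j$, take a real function $y\in C_c^\infty(0,\infty)$. Put $u=-(1+\partial)(1-\partial^2)y$ and $\alpha=u'-u=(1-\partial^2)^2y$, and let
$$a_j=\eps^{-1}\big(e^{-\eps}u(\eps j+\eps)-u(\eps j)\big)=\alpha(\eps j)+O(\eps).$$
For small $\eps$ the sum $\sum a_je^{-\eps j}$ telescopes to zero. Multiplying (\ref{QEI}) by $\eps^4$ and passing to Riemann sums gives
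\begin{equation}\label{QEI2}
\eps E\,(I_0+o(1))+w\,(I_1+o(1))+O(n\eps^2+1)\ge0,
\end{equation}
where
$$I_l=\iint\alpha(\xi)\alpha(\eta)(\xi+\eta)|\xi-\eta|^le^{-|\xi-\eta|}\,d\xi\, d\eta.$$
The error terms depend only on $y$ and $c$, and the terms $o(1)$ tend to zero with $\eps$.

The Fourier transforms of $e^{-|\xi|}$ and $|\xi|e^{-|\xi|}$ are $2/(1+\kappa^2)$ and $2(1-\kappa^2)/(1+\kappa^2)^2$. Hence
$$I_0=4\int\xi\alpha\,(y-y'')\,d\xi,\qquad I_1=4\int\xi\alpha\,(y+y'')\,d\xi.$$
Take $y=b(\xi)\cos R\xi$ for a fixed bump function $b$. As $R\to\infty$, both $I_0$ and $-I_1$ are asymptotic to $2R^6\int\xi b^2\,d\xi$. Fix $R$ with $I_0>0$ and $I_1<-\frac45I_0$. Then (\ref{QEI2}) yields $\eps E\ge\frac34w-C$ for large $n$ and $\eps\le n^{-1/2}$, with $C$ depending only on $c$. We may take $w_0=4C$.
\prend

\begin{lmm}\label{L6}
Given $w$, there is a constant $C$ with the following property. Let $P=\sum P_js^j$ be a real polynomial of degree at most $4w$, and suppose that $s^{-w}P(s)$ is nonnegative and nonincreasing on $(0,s_0]$. Then $P(s_0)\le C\sum_{j\le w}|P_j|s_0^j$.
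\end{lmm}

\pr
Rescale so that $s_0=1$. If there were no such $C$, a limit of normalized counterexamples would be a polynomial $P\ne0$ satisfying the hypothesis, with $P_j=0$ for $j\le w$. But then $s^{-w}P(s)$ is nonnegative, nonincreasing, and tends to zero as $s\downarrow0$. This forces $P=0$.
\prend

\begin{prn}\label{P7}
For every homogeneous $a\in V$ and $k\in\Z$, we have $\|a(k)\phi\|\lesssim n^{\wt(a)/2}$.
\end{prn}

\pr
We may assume $n\ge n_0$. Fix an integer $N\ge2w_0$ and a homogeneous basis of $V_{\le N}$ containing $\1$. Let $K=K(\phi)\ge1$ be the maximum of $n^{-\wt(b)/2}|m(b)|$ over this basis. We claim that for each fixed $k$ and homogeneous $a\in V_{\le N}$,
\begin{equation}\label{claim}
\|a(k)\phi\|^2\lesssim K\,n^{\wt(a)}.
\end{equation}
Since $|m(b)|\le\|b(0)\phi\|$, this gives $K^2\lesssim K$. So $K\lesssim1$, and the proposition follows because $N$ is arbitrary. We prove (\ref{claim}) first for a Hermitian primary $x$ of weight $w\le N$.

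Suppose that $w\le N/2$, and fix $j>w+|k|$. Then
$$L(j)x(k-j)\phi=(wj-k)x(k)\phi,\qquad L(j)x(k)\phi=0.$$
The second relation gives $\|L(-j)x(k)\phi\|^2\lesssim n\|x(k)\phi\|^2$. Pairing the first with $x(k)\phi$, we get
$$\|x(k)\phi\|^2\lesssim n\,g(j-k).$$
Skew-symmetry shows that $x_0x\in L(-1)V_{2w-2}$. By (\ref{mL}) and (\ref{comm}), $g(j-k)$ is therefore a fixed combination of values of $m$ on $V_{\le2w-2}$. Thus $g(j-k)\lesssim Kn^{w-1}$, which proves (\ref{claim}) in this case.

Suppose next that $N/2<w\le N$, so that $w\ge w_0$. Put $s=1-e^{-2\eps}$ and $P(s)=s^{2w}(1-s)^wG(\eps)$. Summing (\ref{comm}) over $k$ gives
$$P(s)=\sum_{i=0}^{2w-1}m(x_ix)\,s^{2w-i-1}(1-s)^{i+1}+s^{2w}\widetilde P(s),$$
where $\widetilde P$ is a polynomial of degree at most $2w$. Since $\wt(x_ix)=2w-i-1$, we have $|P_j|\lesssim Kn^{j/2}$ for $j\le w$. By Lemma \ref{L5},
$$\frac{d}{d\eps}\log(s^wG)\le\frac w\eps-2E\le0\qquad(0<\eps\le n^{-1/2}).$$
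Hence Lemma \ref{L6} applies with $s_0=1-\exp(-2n^{-1/2})$, and it gives $P(s_0)\lesssim K$. Thus $G(n^{-1/2})\lesssim Kn^w$. All terms of $G$ are nonnegative, so (\ref{claim}) follows.

It remains to pass to Virasoro descendants. The claim is clear for $\1$, and $(L(-1)a)(k)$ is a multiple of $a(k)$. Let $l\ge2$. By the formula for a normally ordered product and (\ref{soft}), the vector $(L(-l)a)(k)\phi$ is a fixed finite combination of vectors $L(j)a(k-j)\phi$ and $a(k)\phi$. The energy bounds show that each $L(j)$ costs a factor $\lesssim n\le n^{l/2}$. Induction on the weight now proves (\ref{claim}).
\prend

\prof{T4}
If $R_V$ is finite-dimensional, then $\omega$ is nilpotent by the grading. Conversely, suppose that $\omega^r=0$ in $R_V$ and that $S$ is infinite-dimensional. Then $L(-2)C_2(V)\subseteq C_2(V)$ and $L(-2)^rV\subseteq C_2(V)$. Taking adjoints, $L(2)$ preserves $S$ and $L(2)^rS=0$. Apply the largest nonvanishing power of $L(2)$ to homogeneous vectors of $S$. By (\ref{soft}), this produces primary unit vectors $\phi\in S\cap V_n$ with $n$ arbitrarily large.

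By (\ref{mL}), $m(L(-2)^r\1)\ge n^r$. On the other hand, $L(-2)^r\1$ is a finite sum of vectors $a_{-2}b$ with $\wt(a)+\wt(b)=2r-1$. By (\ref{soft}), $m(a_{-2}b)$ is a fixed finite combination of numbers $(a(-k)^*\phi,b(k)\phi)$ and $(b(-k)^*\phi,a(k)\phi)$. Proposition \ref{P7} and (\ref{adj}) then give $|m(L(-2)^r\1)|\lesssim n^{r-1/2}$. This is a contradiction for large $n$.
\prend

\section{Comparison with a free boson}\label{S3}

Let $V$ be as in Theorem \ref{T3}, and write $T=L(-1)$. By Theorem \ref{T4}, the algebra $R_V[\omega^{-1}]$ is nonzero. It has countable dimension, so its residue fields are equal to $\C$. Hence there is a linear map $p:V\to\C$ with $p(\1)=1$ and
$$p(a_{-1}b)=p(a)p(b),\qquad p(a_mb)=0\quad(m\le-2),\qquad p(\omega)\ne0.$$
In particular $pT=0$. From $p$ we construct a graded vertex algebra $B$ which contains a free boson, and we show that $H_B$ lies between the two sides of (\ref{bound}).

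Following \cite{DGRZ}, put $\beta_m(a,b)=p(a_mb)$ and
$$E_i=\{a\in V\mid \beta_m(a,V)=0\mbox{ for all }m<i-1\}\qquad(i\ge1).$$
Thus $E_1=\ker p$. Give a word $a^1_{m_1}\cdots a^k_{m_k}\1$, with $a^j\in E_{i_j}$, the degree $\sum_j(i_j/2-m_j-1)$. For $s\in\frac12\Z$ let $\CG^s$ be the span of the words of degree at least $s$. Then $\CG^s=V$ for $s\le0$. Induction on the length of a word, using the iterate formula, gives
\begin{equation}\label{filt}
T\CG^s\subseteq\CG^{s+1},\qquad (\CG^s)_m\CG^{s'}\subseteq\CG^{s+s'-m-1}.
\end{equation}

\begin{lmm}\label{L8}
Let $a^j\in E_{i_j}$, and let $F_D$ be the component of total degree $-D$ of $p(Y(a^1,z_1)\cdots Y(a^k,z_k)\1)$. If $2D<\sum i_j$, then $F_D=0$. If $2D=\sum i_j$, then
\begin{equation}\label{mob}
\sum_j(z_j^2\partial_{z_j}+i_jz_j)F_D=0.
\end{equation}
\end{lmm}

\pr
Choose a common locality exponent $N$, and multiply the series by $\Pi=\prod_{j<l}(z_j-z_l)^N$. The fields can then be permuted. Placing the $j$-th field last shows that no negative power of $z_j$ occurs. Placing it first shows that the degree in $z_j$ is at most $d_j=(k-1)N-i_j$.

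Hence $\Pi F_D$ is a polynomial in the tensor product of the simple ${\frak{sl}}_2$-modules of highest weights $d_j$, realized as polynomials of degree at most $d_j$. It is killed by $\sum\partial_{z_j}$ because $pT=0$. If it is nonzero, it is thus a lowest weight vector. Its weight is $2(\deg\Pi-D)-\sum d_j=\sum i_j-2D$, and this must be at most zero. In the case of equality it is also killed by $\sum(z_j^2\partial_{z_j}-d_jz_j)$, which is (\ref{mob}).
\prend

The first assertion says that $p$ kills all words of positive degree, so $\CG^{1/2}=\ker p$. By (\ref{filt}), the space $\bigoplus_{s\ge0}\CG^s/\CG^{s+1/2}$ is a $\frac12\N$-graded vertex algebra with degree zero part $\C\1$. Let $\nu$ be the projection onto that part; it is induced by $p$. The vectors $b$ with $\nu(a_mb)=0$ for all $a$ and $m$ form a proper graded ideal, since a product of modes applied to $b$ is a finite sum of single modes applied to $b$ \cite[Section 4.5]{LL}. Let $B=\bigoplus_sB(s)$ be the quotient by this ideal, and let $H$ be its degree operator. It is generated by the images $\sigma_i(a)\in B(i/2)$ of the vectors $a\in E_i$. We do not yet know that the spaces $B(s)$ are finite-dimensional.

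\begin{lmm}\label{L9}
\begin{itemize}
\item[{\rm (i)}] We have $B=\C\1\oplus\bigoplus_{d>0,\,j\ge0}T^jQ(d)$, where $T$ is injective in positive degrees and $\sigma_i(E_i)\subseteq Q(i/2)\subseteq B(i/2)$. For $u\in Q(d)$ and $u'\in Q(d')$,
$$\nu(Y(u,z)u')=\delta_{d,d'}\langle u,u'\rangle z^{-2d},$$
where $\langle\cdot,\cdot\rangle$ is a nondegenerate symmetric or alternating form on $Q(d)$.
\item[{\rm (ii)}] The vector $J=\sigma_2(\omega-p(\omega)\1)$ generates a free boson $M(1)$, and $B=M(1)\otimes\Omega$, where $\Omega$ is the commutant of $J$. The decomposition in {\rm (i)} holds for $\Omega$ with $Q(d)\cap\Omega$ in place of $Q(d)$, and the form is nondegenerate on this subspace.
\end{itemize}
\end{lmm}

\pr
(i) On the free algebra of words in the symbols $\sigma_i(a)_m$, define a derivation by $\partial\sigma_i(a)_m=(i-m-2)\sigma_i(a)_{m+1}$. By (\ref{mob}), $\nu((\partial v)\1)=0$ for every $v$ in this algebra. If $v\1=0$ in $B$, then
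$$\nu(v'(\partial v)\1)=-\nu((\partial v')v\1)=0$$
for all $v'$, and so $(\partial v)\1=0$. Therefore $L(v\1)=(\partial v)\1$ defines an operator $L$ of degree $-1$ on $B$, with $\nu L=0$.

We have $[L,T]=2H$, because both sides kill $\1$ and have the same commutators with the generators. We also have
$$[L,Y(b,z)]=Y((L+2zH+z^2T)b,z),$$
because both sides are local with the generators and agree on $\1$.

Let $Q(d)=B(d)\cap\ker L$. It contains $\sigma_{2d}(E_{2d})$. For $u\in Q(d)$ we have $LT^ju=j(2d+j-1)T^{j-1}u$. Together with $LB(1)=0$, this gives the decomposition by induction on the degree. Applying $\nu L=0$ to $Y(u,z)u'$ shows that different $Q(d)$ are orthogonal. The form is symmetric or alternating by skew-symmetry, and nondegenerate by the definition of $B$.

(ii) The vector $\omega'=\omega-p(\omega)\1$ lies in $E_2$, since $p(\omega')=0$ and $pT=0$. We have $J_1J=p(L(0)\omega')\1=2p(\omega)\1\ne0$. The operator $J_0$ has degree zero and is induced by $T$, so it vanishes by (\ref{filt}). Thus $J$ is a Heisenberg field with trivial zero mode, whose positive modes act locally nilpotently. This gives $B=M(1)\otimes\Omega$.

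The subalgebra $\Omega$ is stable under $T$, and under $L$ because $[L,J_k]=-kJ_{k+1}$. So it has the stated decomposition. Finally, $\nu(Y(b,z)J_{-k}a)=\nu(J_{-k}Y(b,z)a)=0$ for $b\in\Omega$ and $k>0$. Hence the form remains nondegenerate on $\Omega$.
\prend

We write $H_X(t)=\sum_s(\dim X(s))e^{-st}$ for any graded space $X$. The next proposition replaces the assumption of finite generation.

\begin{prn}\label{P10}
For all $t>0$ we have $H_\Omega(t)\le e^{(\gamma-\pi^2/6)/t}$.
\end{prn}

\pr
Fix $d_0$, and choose finite-dimensional nondegenerate subspaces $Q'(d)\subseteq Q(d)\cap\Omega$ for $0<d\le d_0$. Let $X$ be spanned by $\1$ and the spaces $T^jQ'(d)$ with $d+j\le d_0$. Every finite-dimensional subspace of $\Omega$ lies in such an $X$, so it suffices to bound $H_X(t)$.

For $r\ge1$, let $X_\Delta$ be the part of $X^{\otimes r}$ of total degree at most $\Delta$. Let $Y_N\subseteq\Omega$ be the span of the vectors $u^1_{m_1}\cdots u^r_{m_r}\1$ of degree at most $N$, with homogeneous $u^j\in X$. We first prove that
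\begin{equation}\label{zero}
\dim X_\Delta\le N\dim Y_N\qquad\mbox{for }N=r\Delta+1.
\end{equation}
For homogeneous tensors $\alpha=u_1\otimes\cdots\otimes u_r$ and $\alpha'=u_1'\otimes\cdots\otimes u_r'$, consider the rational function
$$F(\alpha,\alpha';z,w)=\nu\big(Y(u_1,z_1)\cdots Y(u_r,z_r)Y(u_1',w_1)\cdots Y(u_r',w_r)\1\big).$$
We regard $F$ as a square matrix, indexed by a basis of $X_\Delta$ consisting of such tensors.

The determinant of $F$ is not identically zero. To see this, put $z_j=w_j+\delta$ and multiply each entry by $\delta^{\deg\alpha+\deg\alpha'}$. As $\delta\to0$ the entry tends to $\prod_jC(u_j,u_j')$, where $C(a,b)=\nu(Y(a,1)b)$. For $u,u'\in Q'(d)$,
$$C(T^iu,T^ju')=(-1)^i\,\frac{\Gamma(2d+i+j)}{\Gamma(2d)}\,\langle u,u'\rangle.$$
The moment matrices $(\Gamma(2d+i+j))_{0\le i,j\le l}$ are positive definite. Hence $C$ is nondegenerate on the part of $X$ of degree at most $s$, for every $s$. Gaussian elimination now gives two bases of $X$ which are dual under $C$ and adapted to this filtration. It follows that $C^{\otimes r}$ is nondegenerate on $X_\Delta$.

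Fix generic $z$ and $w$. By homogeneity of $F$ we may define
$$D(\zeta)=\det F(\zeta^H\alpha,\alpha';\zeta z,w)=\det F(\alpha,\zeta^{-H}\alpha';z,w/\zeta).$$
This is a power of $\zeta$ times a nonzero rational function. Its poles in $\C^\times$ lie at the points $w_j/z_i$. At such a point the $(\alpha,\alpha')$-entry has a pole of order at most $\deg u_i+\deg u_j'$, since $\Omega$ has no negative degrees. Summing over rows, columns and pairs $(i,j)$, we see that $D$ has at most $2r\Delta\dim X_\Delta$ poles in $\C^\times$, counted with multiplicity.

Let $\Phi_s(\alpha,z)$ be the component of degree $s$ of $Y(u_1,z_1)\cdots Y(u_r,z_r)\1$, viewed as a rational function of $z$ and extended linearly in $\alpha$. It lies in $Y_N$ if $s\le N$. Near $\zeta=0$, the $(\alpha,\alpha')$-entry equals
$$\sum_{s\ge0}\zeta^s\,\nu\big(Y(u_1',w_1)\cdots Y(u_r',w_r)\Phi_s(\alpha,z)\big).$$
The $\alpha$ with $\Phi_s(\alpha,z)=0$ for all $s\le N$ form a subspace of codimension at most $\dim Y_N$. After a constant change of basis in the rows, we see that the order of $D$ at $0$ is at least $N(\dim X_\Delta-\dim Y_N)$. The second expression for $D$ gives the same bound at $\infty$. Comparing zeros and poles,
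$$2N(\dim X_\Delta-\dim Y_N)\le2(N-1)\dim X_\Delta,$$
and this is (\ref{zero}).

We now compare $Y_N$ with $V$. Lift a homogeneous basis of $X$ to $V_{\le w_1}$ for some $w_1$, lifting vectors of degree $d$ to $\CG^d$. A word $u^1_{m_1}\cdots u^r_{m_r}\1$ of degree $s$ in this basis then lifts to $\CG^s\cap V_{\le s+rw_1}$. The operator $J_{-k}$ lifts to $\omega'_{-k}$, which raises the weight in $V$ by at most $k+1$.

Choose a basis of $Y_N$ consisting of such words, and apply the monomials $J_{-k_1}\cdots J_{-k_l}$ with $k_1\ge\cdots\ge k_l\ge1$ and $\sum(k_i+1)=M$. The resulting homogeneous vectors are independent in $B=M(1)\otimes\Omega$, so their lifts are independent in $V$. If $p_2(M)$ is the number of partitions of $M$ into parts at least $2$, we obtain
$$p_2(M)\dim Y_N\le\dim V_{\le N+rw_1+M}.$$
Multiplying by $e^{-sM}$ for $s>0$ and summing over $M$ gives
$$\dim Y_N\le\frac{e^{s(N+rw_1)}}{(1-e^{-s})^2}\,H_V(s)\prod_{k\ge1}(1-e^{-ks}).$$
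Take $s=t/r$ and let $r\to\infty$. Recall that $s\log\prod_k(1-e^{-ks})\to-\pi^2/6$. With (\ref{zero}), we find
$$e^{-t\Delta}\dim X_\Delta\le\exp\big(r(\gamma-\pi^2/6+o(1))/t\big)$$
uniformly for $0\le\Delta\le rd_0$. Since $H_X(t)^r$ is at most the sum of the left side over the $O(r)$ half-integers $\Delta$ in this range, taking $r$-th roots proves the proposition.
\prend

In particular every $B(s)$ is finite-dimensional, and $H_B(t)$ converges for $t>0$.

\begin{lmm}\label{L11}
For all $t>0$ we have $H_V(t)\le H_B(t)$.
\end{lmm}

\pr
From $pT=0$ we get
$$\beta_m(a,Tb)=m\beta_{m-1}(a,b)=-\beta_m(Ta,b).$$
It follows that, for $n\geq1$, the left kernel of $\beta_{n-1}$ is $\C\1\oplus E_{n+1}$. It also follows that for $a\in E_1$, we have $Ta\in E_{i+1}$ if and only if $a\in E_i$. Put $e_i=\dim E_i/E_{i+1}$ and $e_0=0$. The rank of $\beta_{n-1}$ is $\rho_n(p)=e_1+\cdots+e_n$.

We show by induction on $i$ that $e_i$ is finite and
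\begin{equation}\label{ei}
e_i\le e_{i-1}+\dim Q(i/2).
\end{equation}
Let $R$ be the radical of $\beta_{i-1}$ on $E_i$. On $E_i$ we have $\beta_{i-1}(a,b)=\langle\sigma_i(a),\sigma_i(b)\rangle$, so $\dim E_i/R\le\dim Q(i/2)$. For $a\in R$, the functional $\beta_{i-1}(a,\cdot)$ kills $\1$, $E_i$ and $TE_1$. Thus $R/E_{i+1}$ embeds in the dual of $E_1/(E_i+TE_1)$. This space is zero for $i=1$. For $i\ge2$ it has dimension $e_{i-1}$, because $T:E_1/E_{i-1}\to E_1/E_i$ is injective. This proves (\ref{ei}).

With $x=e^{-t/2}$, Lemma \ref{L9} and (\ref{ei}) give
\begin{equation}\label{rho}
H_B(t)=1+\sum_{i\ge1}\frac{x^i\dim Q(i/2)}{1-x^2}\ge1+\frac{(1-x)^2}{1-x^2}\sum_{n\ge1}\rho_n(p)x^n.
\end{equation}
For $\lambda\ne0$, the functional $p\circ\lambda^{L(0)}$ gives the same ranks as $p$. As $\lambda\to0$ it tends to the vacuum projection $p_0$. Hence $\rho_n(p)\ge\rho_n(p_0)$.

Let $q_w$ be the dimension of the space of quasi-primary vectors of weight $w\geq1$ in $V$. For such vectors $a,b$, the number $p_0((T^ia)_{n-1}T^jb)$ vanishes unless their weights are equal and $i+j=n-2w$. In that case it is a nonzero constant times their invariant pairing. Since $V$ is self-dual,
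$$\rho_n(p_0)=\sum_{2w\le n}(n-2w+1)q_w.$$
The right side of (\ref{rho}) is therefore at least $1+\sum_wq_wx^{2w}/(1-x^2)=H_V(t)$.
\prend

\prof{T3}
By Lemma \ref{L9}(ii), $H_B(t)=H_\Omega(t)\prod_k(1-e^{-kt})^{-1}$. Thus (\ref{bound}) follows from Proposition \ref{P10} and Lemma \ref{L11}. The transformation law of the eta-function gives $\prod_k(1-e^{-kt})^{-1}\sim\sqrt{t/2\pi}\,e^{\pi^2/6t}$, which proves the last assertion.
\prend

\section{Spectra of commutant pairs}\label{S4}

The next lemma serves for both main theorems.

\begin{lmm}\label{L12}
Let $A$ be a unitary VOA of central charge $c$ which is not $C_2$-cofinite, and let $c'$ be real. Let $a_i>0$ and $h_i,h_i'\ge0$ be countable families. Suppose that for every $t>0$ the following series converge and
\begin{equation}\label{lim}
\lim_{t'\downarrow0}e^{-\pi^2c'/6t'}\sum_ia_ie^{-t(h_i-c/24)-t'h_i'}=e^{\pi^2c/6t}H_A(4\pi^2/t).
\end{equation}
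Put $h_*=(c-\ceff(A))/24$. Then for every $\delta>0$, the expression
\begin{equation}\label{mass}
e^{-\pi^2c'/6t'}\sum_{h_*<h_i<h_*+\delta}a_ie^{-t'h_i'}
\end{equation}
stays between two positive constants as $t'\downarrow0$. In particular, $h_*$ is the limit of a strictly decreasing sequence of the $h_i$.
\end{lmm}

\pr
Let $\mu_{t'}$ be the measure on $[0,\infty)$ which gives mass $a_ie^{-\pi^2c'/6t'-t'h_i'}$ to $h_i$ for each $i$. By (\ref{lim}), its Laplace transform converges at every $t>0$. The continuity theorem \cite[XIII.1]{F} shows that $\mu_{t'}$ converges vaguely to a positive measure $\mu$, whose Laplace transform is the limit. With $s=4\pi^2/t$, this says that
$$e^{sc/24}H_A(s)=\int e^{-4\pi^2(h-c/24)/s}\,d\mu(h).$$
Taking logarithms and letting $s\downarrow0$, we see that $\gamma(A)$ is finite and that $h_*$ is the minimum of the support of $\mu$. Theorem \ref{T3} now gives
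$$\int e^{-4\pi^2(h-h_*)/s}\,d\mu(h)=e^{sc/24}e^{-\gamma(A)/s}H_A(s)=O(\sqrt s).$$
Hence $\mu(\{h_*\})=0$. Since $h_*$ belongs to the support, the open interval $I=(h_*,h_*+\delta)$ has positive measure. The expression (\ref{mass}) is $\mu_{t'}(I)$. Its lower limit is at least $\mu(I)>0$, and its upper limit is at most $\mu(\bar I)<\infty$.
\prend

\prof{T1}
By \cite[Theorem 2 and Proposition 3]{DRXZ}, each $W^j$ is unitary, and its lowest weight is positive for $j\ne1$. By \cite{DJX}, the entries $s_{1j}$ of the $S$-matrix are therefore positive. The modes of $e$ and $f$ give commuting unitary representations of the Virasoro algebra on $W^j$. So $e(0)$ and $f(0)$ are commuting nonnegative operators with sum $L(0)$. It follows that
$$Z_j(\tau_1,\tau_2)=\Tr_{W^j}\,e^{2\pi i\tau_1(e(0)-c_e/24)+2\pi i\tau_2(f(0)-c_f/24)}$$
converges absolutely and locally uniformly when both variables lie in the upper half-plane. This is the hypothesis of \cite[Theorem 1]{KM} for the vacuum vector, and that theorem gives
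\begin{equation}\label{KM}
Z_1(-1/\tau_1,-1/\tau_2)=\sum_{j=1}^rs_{1j}Z_j(\tau_1,\tau_2).
\end{equation}

Put $\tau_1=it/2\pi$ and $\tau_2=it'/2\pi$, multiply (\ref{KM}) by $e^{-\pi^2c_f/6t'}$, and let $t'\downarrow0$. By dominated convergence, only the kernel of $f(0)$ in $V$ survives on the left. By unitarity this kernel is $\ker f(-1)=U$. We obtain (\ref{lim}) with $A=U$, $c=c_e$ and $c'=c_f$. Here $i$ runs over joint eigenbases of the $W^j$, and $a_i=s_{1j}$ for a vector of $W^j$.

If $U$ is not regular, then it is not $C_2$-cofinite. Lemma \ref{L12} gives the stated accumulation, and $\Sigma_e$ is not discrete.

If $U$ is regular, then each $W^j$ is a sum of simple $U$-modules, of which there are finitely many types. So $\Sigma_e$ meets finitely many classes modulo $\Z$, and it is discrete. This proves the equivalence of (i) and (iii). In this case the eigenvalues of $f(0)=L(0)-e(0)$ also meet finitely many classes, so $\Sigma_f$ is discrete. Applying the same equivalence to $f$, we find that $U^c$ is regular. By symmetry, (ii) implies (i).
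\prend

\section{Applications}\label{S5}

We begin with the partition function of a CFT.

\prof{T2}
Multiply (C2) by $e^{-\pi^2\bar c/6t'}$ and let $t'\downarrow0$. On the left only $\ker\bar L_0$ survives. By (C3) we obtain (\ref{lim}) with $c'=\bar c$ and $a_i=1$, where $i$ runs over a joint eigenbasis. The same holds with the two sides interchanged.

If $A$ is regular, the spectrum of $L_0$ meets finitely many classes modulo $\Z$, so it is discrete. By (C1), the same is true for $\bar L_0$. Lemma \ref{L12} applied to $\bar A$ then shows that $\bar A$ is $C_2$-cofinite, hence regular. So the theory is rational exactly when $A$ is regular.

If $A$ is not regular, Lemma \ref{L12} gives (i). This also completes the proof of the first assertion. By (i) and (C1), infinitely many states have $h\in(h_*,h_*+\delta)$ and their weights $\bar h$ are unbounded. The upper bound on (\ref{mass}) therefore forces $\bar c>0$. The two bounds together give
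$$\log\sum_{h_*<h<h_*+\delta}e^{-t'\bar h}\sim\frac{\pi^2\bar c}{6t'}\qquad(t'\downarrow0),$$
and (ii) follows from Kohlbecker's Tauberian theorem \cite[Theorem 4.12.1]{BGT}.

Finally, start from a state of weight $h$ and apply lowering modes of $A$ and $\bar A$ as long as possible. We reach a primary state whose weight is nonnegative and lies in $h-\N$. The weights in (i) meet infinitely many classes modulo $\Z$, and this proves (iii).
\prend

Theorem \ref{T1} also shows that, in the unitary setting, the regularity of the commutant need not be assumed in \cite[Theorem 2]{KM}.

\begin{cry}
Let $V$ be a regular unitary VOA, and let $U_0$ be a regular subVOA whose Virasoro element $e$ is real. Then $U_0^c$ and $(U_0^c)^c$ are regular. If $(U_0^c)^c=U_0$, then each simple $U_0$-module occurs in a simple $V$-module.
\end{cry}

\pr
Since $U_0$ is regular, $\Sigma_e$ meets finitely many classes modulo $\Z$. We have $U_0^c={\rm Com}_V(e)$ and $(U_0^c)^c={\rm Com}_V(f)$, so Theorem \ref{T1} gives the first assertion. These algebras are simple, self-dual and of CFT-type. Hence \cite[Theorem 2]{KM} gives the second.
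\prend

\begin{rmk}\rm
(i) A regular VOA has rational central charge \cite{DLM}. Theorem \ref{T1} therefore gives accumulation for every real conformal vector of irrational central charge in a regular unitary VOA. This includes the unitary irrational solutions of the Virasoro master equation at positive integral level \cite{HKOC}, and no description of their commutants is needed.

(ii) Theorems \ref{T3} and \ref{T4} fail without unitarity. The simple affine VOA of ${\frak{sl}}_2$ at level $-1/2$ is the even part of a $\beta\gamma$-system. It is not $C_2$-cofinite, but $\omega$ is nilpotent in $R_V$, and $H_V(t)$ is asymptotic to a positive multiple of $e^{\pi^2/3t}$.

(iii) One may expect the closure of the spectrum in the irrational case to contain the whole half-line $[h_*,\infty)$. We have not proved this.
\end{rmk}

\begin{thebibliography}{ACHMP}
\bibitem[ACHMP]{ACHMP} N.~Afkhami-Jeddi, K.~Colville, T.~Hartman, A.~Maloney, E.~Perlmutter, Constraints on higher spin CFT$_2$, JHEP 05 (2018), 092.
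\bibitem[BGT]{BGT} N.~Bingham, C.~Goldie, J.~Teugels, Regular Variation, Cambridge University Press, 1987.
\bibitem[BOSW]{BOSW} N.~Benjamin, H.~Ooguri, S.-H.~Shao, Y.~Wang, Lightcone modular bootstrap and pure gravity, Phys. Rev. D 100 (2019), 066029.
\bibitem[CLWY]{CLWY} S.~Collier, Y.-H.~Lin, Y.~Wang, X.~Yin, Modular bootstrap revisited, JHEP 09 (2018), 061.
\bibitem[DGRZ]{DGRZ} C.~Dong, X.~Gao, L.~Ren, Y.~Zhu, Zhu's algebra and $C_2$-cofiniteness of vertex operator algebras, arXiv:2612.50767.
\bibitem[DJX]{DJX} C.~Dong, X.~Jiao, F.~Xu, Quantum dimensions and quantum Galois theory, Trans. Amer. Math. Soc. 365 (2013), 6441--6469.
\bibitem[DL]{DL} C.~Dong, X.~Lin, Unitary vertex operator algebras, J. Algebra 397 (2014), 252--277.
\bibitem[DLM]{DLM} C.~Dong, H.~Li, G.~Mason, Modular-invariance of trace functions in orbifold theory and generalized Moonshine, Comm. Math. Phys. 214 (2000), 1--56.
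\bibitem[DRXZ]{DRXZ} C.~Dong, L.~Ren, F.~Xu, Y.~Zhu, The equivalence of rationality and $C_2$-cofiniteness for unitary vertex operator algebras, arXiv:2612.44915.
\bibitem[F]{F} W.~Feller, An Introduction to Probability Theory and Its Applications, Vol.~II, 2nd ed., Wiley, 1971.
\bibitem[FH]{FH} C.~Fewster, S.~Hollands, Quantum energy inequalities in two-dimensional conformal field theory, Rev. Math. Phys. 17 (2005), 577--612.
\bibitem[FZ]{FZ} I.~Frenkel, Y.~Zhu, Vertex operator algebras associated to representations of affine and Virasoro algebras, Duke Math. J. 66 (1992), 123--168.
\bibitem[GW]{GW} R.~Goodman, N.~Wallach, Projective unitary positive-energy representations of ${\rm Diff}(S^1)$, J. Funct. Anal. 63 (1985), 299--321.
\bibitem[HKOC]{HKOC} M.~Halpern, E.~Kiritsis, N.~Obers, K.~Clubok, Irrational conformal field theory, Phys. Rep. 265 (1996), 1--138.
\bibitem[KM]{KM} M.~Krauel, M.~Miyamoto, A modular invariance property of multivariable trace functions for regular vertex operator algebras, J. Algebra 444 (2015), 124--142.
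\bibitem[LL]{LL} J.~Lepowsky, H.~Li, Introduction to Vertex Operator Algebras and Their Representations, Birkh\"auser, 2004.
\bibitem[PQR]{PQR} S.~Pal, J.~Qiao, S.~Rychkov, Twist accumulation in conformal field theory: a rigorous approach to lightcone bootstrap, Comm. Math. Phys. 402 (2023), 2169--2214.
\bibitem[Z]{Z} Y.~Zhu, Modular invariance of characters of vertex operator algebras, J. Amer. Math. Soc. 9 (1996), 237--302.
\end{thebibliography}
\end{document}
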